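# The sharp exponential rate of the De Giorgi–Nash Hölder exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. For $\operatorname{div}(A\nabla u)=0$ with symmetric measurable coefficients $I\le A\le KI$, we prove that the optimal Hölder exponent is
$$K^{O(1)}\exp\Big(-\frac{\pi(d-2)}4\sqrt K\Big).$$
The constant in the exponential is halved for scalar coefficients and doubled for nonsymmetric ones. We also find the critical constant in the double-exponential integrability condition that ensures continuity for non-uniformly elliptic equations.

## 1. Introduction

Throughout, $d\ge3$ and $b=d-2$. We study weak solutions of
$$\operatorname{div}(A\nabla u)=0\tag{1.1}$$
for three classes of real measurable coefficients:

- $\mathcal A_1(K)$: scalar fields $A=aI$ with $1\le a\le K$;
- $\mathcal A_2(K)$: symmetric fields with $I\le A\le KI$;
- $\mathcal A_4(K)$: all fields with $A\xi\cdot\xi\ge|\xi|^2$ and $|A\xi|^2\le K\,A\xi\cdot\xi$.

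For $\nu\in\{1,2,4\}$, let $\alpha_\nu(d,K)$ be the supremum of those $\alpha$ for which every solution with $A\in\mathcal A_\nu(K)$ is locally $C^{0,\alpha}$. It is positive by the theorem of De Giorgi and Nash.

### Previous results

In the plane, Piccinini and Spagnolo [PS] proved that the optimal exponent is $K^{-1/2}$ for symmetric coefficients and $\frac4\pi\arctan K^{-1/2}$ for scalar ones. For $d\ge3$, the best known bounds for large $K$ are
$$e^{-C_d\sqrt K}\le\alpha_2(d,K)\le e^{-c_d\sqrt K},$$
with unspecified constants. The lower bound comes from the Harnack inequality of Bombieri and Giusti [BG]. The upper bound was proved in 2026 by Guerra [G], who thereby disproved the conjecture that the dependence on $K$ is algebraic. He mentions, and leaves open, the determination of the optimal constant as $K\to\infty$; see also [AAKT]. His examples are strongly anisotropic.

For unbounded coefficients $I\le A\le\Lambda(x)I$, De Giorgi conjectured in 1995 that $e^\Lambda\in L^1$ implies continuity of solutions. Zhong [Z] gave discontinuous solutions for scalar coefficients that just fail this condition. Guerra [G] disproved the conjecture with anisotropic coefficients satisfying $\exp\exp(\gamma\sqrt\Lambda)\in L^1$ for small $\gamma$. He also observed that, by [AADKM], the same condition with large $\gamma$ implies continuity. The critical value of $\gamma$ was left open.

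### New results

We determine both constants. Set
$$c_\nu=\frac{\nu\pi(d-2)}8 .$$

**Theorem 1.** *There is $C=C(d)$ such that the following hold for $\nu\in\{1,2,4\}$.*

*(a) If $K\ge2$, $A\in\mathcal A_\nu(K)$, and $u\in H^1(B_R)$ is a bounded solution of (1.1), then*
$$\operatorname*{osc}_{B_r}u\le2\Big(\frac rR\Big)^{\alpha}\operatorname*{osc}_{B_R}u\quad(0<r<R),\qquad \alpha=K^{-C}e^{-c_\nu\sqrt K}.$$

*(b) If $K\ge C$, there are $A\in\mathcal A_\nu(K)$ and a solution in $B_1$ that is not Hölder continuous at $0$ with exponent $K^Ce^{-c_\nu\sqrt K}$. For $\nu=1$ the conductivity takes only the values $1$ and $K$.*

*Consequently, as $K\to\infty$,*
$$\log\frac1{\alpha_\nu(d,K)}=\frac{\nu\pi(d-2)}8\sqrt K+O_d(\log K).$$

In the next theorem, a *finite-energy solution* is a distributional solution $u\in W^{1,1}_{\rm loc}$ with $A\nabla u\cdot\nabla u\in L^1_{\rm loc}$.

**Theorem 2.** *Fix $\theta\in[0,1]$ and $\gamma>0$. Consider scalar ($\nu=1$) or symmetric ($\nu=2$) fields on $B_1$ such that, for some function $\Lambda\ge1$,*
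$$\Lambda^{-\theta}I\le A\le\Lambda^{1-\theta}I,\qquad\int_{B_1}\exp\exp(\gamma\sqrt\Lambda)\,dx<\infty.\tag{1.2}$$

*(a) If $\gamma>c_\nu$, every finite-energy solution is continuous. Locally it has modulus of continuity $O\big(\exp(-(\log\frac1r)^\tau)\big)$ for every $0<\tau<1-c_\nu/\gamma$.*

*(b) If $\gamma<c_\nu$, some such field has a bounded finite-energy solution with no continuous representative. This solution is a limit of smooth functions in the energy norm.*

In particular, De Giorgi's conjecture fails even for scalar coefficients. We do not determine the power of $K$ in Theorem 1 or the endpoint $\gamma=c_\nu$ in Theorem 2.

### Ideas of the proof

Our use of highly conducting fibres echoes a three-dimensional example of Briane and Vanninathan [BV]. There the fibres freeze the potential along their direction. This produces an anomalous first Bloch eigenvalue when the Bloch parameter is not orthogonal to the fibres.

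A Bloch parameter is also present in the regularity problem. Put $t=\log|x|$ and $u=e^{-bt/2}\varphi$. The energy of $u$ becomes the Bloch form
$$\int_{\mathbb R\times S^{d-1}}A(\nabla+i\eta)\varphi\cdot\overline{(\nabla+i\eta)\varphi},\qquad \eta=\tfrac{ib}2e_t .$$
The parameter is imaginary, and vanishes exactly when $d=2$. We choose fibres making an angle of about $K^{-1/2}$ with $e_t$ and leading from the equator to the two poles. This is an optimally tuned form of the double-well effect found by Guerra [G]. Our scalar example is a Bloch wave of a two-phase medium that is periodic in $t$. We share the fibre theme of [BV], but use none of its theorems.

The main step, Theorem 1(a), shows that no other medium does substantially worse. Its proof uses no Harnack inequality. We follow the flux of a dipole across exponentially many scales. If little flux is lost, the isoperimetric inequality forces both the positive and the negative part of the dipole to occupy more than half of a typical sphere, which is impossible. The use of level sets is in the spirit of Talenti [T], and the competition between two phases in that of Alt, Caffarelli and Friedman [ACF].

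Unless stated otherwise, $C$ and implicit constants depend only on $d$. We write $S=S^{d-1}$.

## 2. Proof of Theorem 1(a)

Each class is defined by a closed convex set of matrices that is invariant under transposition. For $\nu=4$, note that the second condition says $\|A-\frac K2I\|\le\frac K2$.

The sharp constants enter through the inequality
$$\big(\sqrt K|\xi|+|A\xi|\big)^2\le\kappa\sqrt K\,A\xi\cdot\xi,\qquad\kappa=\nu\sqrt K+3.\tag{2.1}$$
For $\nu=1$ it follows from $(\sqrt K+a)^2/a\le(\sqrt K+1)^2$ for $1\le a\le K$. For $\nu=2$ it follows from $K|\xi|^2+|A\xi|^2\le(K+1)A\xi\cdot\xi$. For $\nu=4$, both $\sqrt K|\xi|$ and $|A\xi|$ are at most $(KA\xi\cdot\xi)^{1/2}$.

**Proposition 3.** *There are $C_1,K_0$ depending only on $d$ with the following property. For $K\ge K_0$ set*
$$N=\frac{\pi b\kappa}8+C_1\log K,\qquad\delta=e^{-N},\qquad T=\frac{10K}\delta,\qquad D=B_{e^T}.$$
*Then every bounded solution $u\in H^1(D)$ with $A\in\mathcal A_\nu(K)$ satisfies $\operatorname{osc}_{B_1}u\le\frac12\operatorname{osc}_Du$.*

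Scaling and iteration give Theorem 1(a) with exponent $(\log2)/T$. The range $2\le K<K_0$ follows by enlarging $C$, since $\mathcal A_\nu(K)\subset\mathcal A_\nu(K_0)$.

*Proof.* The constants $C$ below do not depend on $C_1$. We choose $K_0$ after $C_1$, so we may assume $N\le C\sqrt K$.

We may also assume that $A$ is real analytic and that $u$ is smooth on $\overline D$. Indeed, extend $A$ by $I$ and convolve it with Gaussians, which preserves its class. Approximate $u$ in $H^1(D)$ by smooth functions of no larger oscillation, and use these as boundary data. The resulting solutions converge to $u$ in $H^1(D)$.

Suppose that the conclusion fails.

### Step 1. The dipole and its flux

There is a difference $f$ of two probability densities in $C_c^\infty(B_1)$ such that $\int fu>\frac12\operatorname{osc}_Du$. Solve
$$-\operatorname{div}(A^T\nabla v)=f\ \text{ in }D,\qquad v=0\ \text{ on }\partial D,$$
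and put $J=-A^T\nabla v$. The function $v$ is smooth on $\overline D$ and analytic in $D\setminus\overline B_1$. The total flux of $J$ through $\partial B_r$ is zero for $r\ge1$. Green's formula gives $\int fu=\int_{\partial D}u\,J\cdot n$. Hence
$$\int_{\partial D}(J\cdot n)_+>\tfrac12.\tag{2.2}$$

For $0<t<T$, write $r=e^t$ and $v^t(\omega)=v(r\omega)$ for $\omega\in S$. The function $v^t$ is not constant. Otherwise, integration by parts would show that $v$ has zero energy in $D\setminus B_r$, contradicting (2.2). By analyticity, the critical set and every level set of $v^t$ have measure zero.

For a continuous function $\varphi$ and a regular value $s$ of $v^t$, set
$$\langle\varphi\rangle(t,s)=\int_{\{v^t=s\}}\frac{\varphi}{|\nabla_Sv^t|}\,d\mathcal H^{d-2}.$$
By the coarea formula, $s\mapsto\int_{\{v^t>s\}}\varphi\,d\omega$ is absolutely continuous, with derivative $-\langle\varphi\rangle$.

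Put $g=-r\nabla v$ and $\sigma=A^Tg$, and define
$$Q(t,s)=r^b\int_{\{v^t>s\}}\sigma\cdot\omega\,d\omega,\qquad E(t,s)=r^b\langle\sigma\cdot g\rangle\ge0.$$
Thus $Q$ is the flux of $J$ through $\partial B_r\cap\{v>s\}$. It is jointly continuous.

Let $0\le\varphi\in C_c(0,\infty)$ and $\Phi(s)=\int_0^s\varphi$. The divergence theorem applied to $\Phi(v)J$ gives
$$\int\varphi(s)Q(t,s)\,ds=\int_{D\setminus B_r}\varphi(v)A\nabla v\cdot\nabla v
\le\int_D\varphi(v)A\nabla v\cdot\nabla v=\int f\Phi(v)\le\int\varphi.\tag{2.3}$$
By the first equality, the coarea formula and continuity in $t$, for almost every $s>0$ we have
$$Q(t,s)=\int_t^TE(\tau,s)\,d\tau\qquad\text{for all }t\in(0,T).\tag{2.4}$$
It follows from (2.3), (2.4) and continuity that, for every $s\ge0$, the function $Q(\cdot,s)$ is nonincreasing with values in $[0,1]$.

Let $F(t)=Q(t,0)$. Near a point of $\partial D$ where $J\cdot n\ne0$, the function $v$ has the sign of $J\cdot n$. By dominated convergence, $F(t)$ tends to the integral in (2.2) as $t\uparrow T$. Therefore
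$$\tfrac12\le F\le1.$$
All of this applies equally to $-v$. The function $F$ is the same for both signs, because the total flux vanishes.

### Step 2. Both phases are present on most spheres

By (2.3) for $\pm v$, we have $\int_{\{|v|\le s\}}|\nabla v|^2\le2s$. Sobolev's inequality for the truncation of $v$ gives $|\{|v|>s\}|\le Cs^{-d/(d-2)}$. Taking $s=\lambda^{(d-2)/(d-1)}$, we obtain the standard estimate
$$|\{|\nabla v|>\lambda\}|\le2s\lambda^{-2}+Cs^{-d/(d-2)}\le C\lambda^{-d/(d-1)}.$$
Set $W=r^bv$ and $G=r^b|g|$. After rescaling, these bounds give, for $0\le\tau\le T-1$ and $\eta>0$,
$$\int_\tau^{\tau+1}\!\!\int_SG^{1+1/d}\,d\omega\,dt\le C,\qquad
\int_\tau^{\tau+1}\!\!\int_SG^2\mathbf 1_{\{|W|\le\eta\}}\,d\omega\,dt\le C\eta.\tag{2.5}$$

Let $\varepsilon=K^{-4}$. Call $t$ *good* if
$$\int_SG^{1+1/d}\le K\qquad\text{and}\qquad\int_SG^2\mathbf 1_{\{|W|\le\varepsilon\}}\le K^{-3}.$$
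By (2.5), in any interval of length $K$ the values of $t$ that are not good have measure at most $C$.

For good $t$, the bound $|\sigma|\le K|g|$ and Hölder's inequality give
$$\tfrac12\le F(t)\le K\int_{\{W>0\}}G\le CK^{-1/2}+K^2|\{W>\varepsilon\}|^{1/(d+1)}.$$
The same holds for $-W$. Hence, for large $K$ and good $t$,
$$|\{\omega:W>\varepsilon\}|\ge K^{-C},\qquad|\{\omega:W<-\varepsilon\}|\ge K^{-C}.\tag{2.6}$$

### Step 3. A window with little loss of flux

The interval $(0,T)$ contains more than $1/\delta$ disjoint closed intervals of length $3K$. On one of them, $F$ decreases by at most $\delta$. By (2.5), the first unit subinterval of this interval contains a point $t_0$ at which
$$\int_SG^2\mathbf 1_{\{|W|\le e^{-bK}\}}\le Ce^{-bK}.$$
Put $t_1=t_0+K$ and $t_2=t_0+2K$. For $0\le s\le e^{-bt_1}$ and large $K$,
$$|Q(t_0,s)-F(t_0)|\le CKe^{-bK/2}\le\delta.$$
Define
$$Y(t,s)=F(t_0)+2\delta-Q(t,s).$$
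Since $Q$ is nonincreasing in $t$, on $[t_1,t_2]\times[0,e^{-bt_1}]$ we have
$$\delta\le Y\le2,\qquad Y(t,0)\le3\delta.\tag{2.7}$$
By (2.4), for almost every $s$ in this range,
$$\int_{t_1}^{t_2}\frac EY\,dt=\log\frac{Y(t_2,s)}{Y(t_1,s)}\le N+1.\tag{2.8}$$

### Step 4. The inequality on one sphere

Fix a good $t\in[t_1,t_2]$, and let $0\le s\le s_*:=\varepsilon r^{-b}$. Primes denote derivatives in $s$.

Let $\Theta(t,s)$ be the geodesic radius of a spherical cap with the same measure as $\{v^t>s\}$. Let $P=|S^{d-2}|\sin^b\Theta$ be the perimeter of that cap. By (2.6),
$$K^{-C}\le\Theta\le\pi-K^{-C}.$$
The function $\Theta$ is nonincreasing and absolutely continuous in $s$, and $\langle1\rangle=P|\Theta'|$. Since the sine is unimodal on $[0,\pi]$,
$$P\ge K^{-C},\qquad\int_0^{s_*}|(\log P)'|\,ds\le C\log K.\tag{2.9}$$

Caps minimize perimeter among subsets of $S$ of given measure. Hence, for almost every $s$,
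$$\langle|g|\rangle\ge\mathcal H^{d-2}(\{v^t=s\})\ge P.$$
Also $|Y'|\le r^b\langle|\sigma|\rangle$. Apply (2.1) to $A^T$ and use the Cauchy–Schwarz inequality for $\langle\cdot\rangle$. This gives
$$\sqrt K\,r^bP+|Y'|\le\big(\kappa\sqrt K\,r^bE\,P|\Theta'|\big)^{1/2}.\tag{2.10}$$

Introduce
$$\ell=\log(r^bs+\delta),\qquad X=\Big(\frac{Y}{\sqrt K\,Pe^{\ell}}\Big)^{1/2}.$$
Dividing (2.10) by $(\sqrt K\,YPe^\ell)^{1/2}$, we get
$$\frac{\ell'}X+X|(\log Y)'|\le\Big(\kappa\,|\Theta'|\,\frac EY\,\ell'\Big)^{1/2}.\tag{2.11}$$

To bound the left side from below, let
$$\psi(X)=\min(X,2),\qquad\Psi(X)=\int_0^X\frac{\psi(z)}z\,dz.$$
Then $X^{-1}+\psi(X)\ge2$ and $0\le\Psi(X)\le2+2\log_+X$. Since $(\log Y)'=2X'/X+\ell'+(\log P)'$, we have
$$\frac{\ell'}X+X|(\log Y)'|\ \ge\ \frac{\ell'}X+\psi(X)(\log Y)'\ \ge\ 2\ell'+2(\Psi(X))'-2|(\log P)'|.$$
By (2.7) and (2.9), $X(0)\le K^C$. Moreover,
$$\ell(s_*)-\ell(0)=\log(1+\varepsilon/\delta)\ge N-4\log K.$$
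So the integral over $[0,s_*]$ of the left side of (2.11) is at least $2(N-C\log K)$, which is positive for large $K$.

Put $\Theta_+(t)=\Theta(t,0)$, so that $\int_0^{s_*}|\Theta'|\le\Theta_+(t)$. Applying Cauchy–Schwarz to the integral of the right side of (2.11), we conclude that
$$\frac{4(N-C\log K)^2}{\kappa\,\Theta_+(t)}\le\int_0^{\varepsilon e^{-bt}}\frac{E(t,s)}{Y(t,s)}\,\frac{ds}{s+\delta e^{-bt}}.\tag{2.12}$$

### Step 5. Adding the two phases

Let $\mathcal G$ be the set of good $t\in[t_1,t_2]$, so that $|\mathcal G|\ge K-C$. Integrate (2.12) over $\mathcal G$. By Tonelli's theorem and (2.8),
$$\frac{4(N-C\log K)^2}\kappa\int_{\mathcal G}\frac{dt}{\Theta_+}
\le(N+1)\int_0^{\varepsilon e^{-bt_1}}\frac{ds}{s+\delta e^{-bt_2}}\le(N+1)(bK+N).$$
The same estimate holds for $-v$, with the same $\mathcal G$ and with the radius $\Theta_-(t)$ associated with $\{v^t<0\}$. We have $\Theta_++\Theta_-=\pi$, so $\Theta_+^{-1}+\Theta_-^{-1}\ge4/\pi$. Adding the two estimates yields
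$$\frac{(N-C\log K)^2}{N+1}\le\frac{\pi\kappa}8\cdot\frac{bK+N}{K-C}\le\frac{\pi b\kappa}8+C,$$
where we used $\kappa,N\le C\sqrt K$. The left side is at least $N-2C\log K-1$. This contradicts the definition of $N$ when $C_1$ is large enough. ∎

## 3. The extremal media

Use the coordinates $t=\log|x|\le0$ and $y=\arcsin(x_d/|x|)$, with corresponding unit vectors $e_t,e_y$. Let $q(t)$ and $\rho(t)$ be smooth and positive, with
$$q\ge q_0,\qquad|q'|+|q''|+|\rho'/\rho|\le q^{-3},\tag{3.1}$$
where $q_0=q_0(d)$ is large.

In the upper half ball $B_1^+$, set $A=\rho M$. With respect to $\operatorname{span}(e_t,e_y)$ and its orthogonal complement, $M$ is one of the matrices
$$\text{(S)}\quad\begin{pmatrix}1+q^2&q\\q&2\end{pmatrix}\oplus(q^2+2)I,
\qquad\qquad\text{(N)}\quad\begin{pmatrix}1&q\\-q&1\end{pmatrix}\oplus I.$$
Extend $A$ to the lower half ball by $A(\mathsf Rx)=\mathsf RA(x)\mathsf R$, where $\mathsf R$ is the reflection in $\{x_d=0\}$.

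In case (S), the first block is the identity plus the fibre term $(qe_t+e_y)^{\otimes2}$. The matrix $M$ has eigenvalue $1$ in the direction $e_t-qe_y$, and eigenvalue $q^2+2$ on the orthogonal hyperplane. In case (N), $M\in\mathcal A_4(q^2+1)$.

We write the first block as $\begin{pmatrix}p&q\\\pm q&m\end{pmatrix}$. Thus $m=2$ with the upper sign in case (S), and $m=1$ with the lower sign in case (N). Define
$$\mu=\frac{bq}m,\qquad\beta=q^de^{-\pi\mu/2},\qquad h(t)=\exp\Big(-\int_t^0\beta(\tau)\,d\tau\Big).\tag{3.2}$$

**Lemma 4 (barrier).** *There is a bounded function $w$, locally Lipschitz on $\overline{B_1^+}\setminus\{0\}$, such that $\operatorname{div}(A\nabla w)\ge0$ in $B_1^+$, $w\le0$ on $\{x_d=0\}$, and $w(e^te_d)\ge h(t)/2$.*

*Proof.* For functions of $(t,y)$, the expression $|x|^2\rho^{-1}\operatorname{div}(A\nabla w)$ equals
$$\mathcal Lw=\Big(\partial_t+b+\frac{\rho'}\rho\Big)(pw_t+qw_y)+(\partial_y-b\tan y)(\pm qw_t+mw_y).$$

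*A strict subsolution.* We have $h'=\beta h$. By (3.1), both $h''$ and $h'''$ are $O(q^{-3})h'$. Put $k=qh'/m$, so that $k'$ and $k''$ are $O(q^{-2})h'$. Let
$$H=h\pm(\tfrac\pi2-y)k.$$
Then $h/2\le H\le2h$, and direct computation gives
$$pH_t+qH_y=\Big(1+\frac{q^2}m\Big)h'\pm p(\tfrac\pi2-y)k',\qquad
\pm qH_t+mH_y=q(\tfrac\pi2-y)k'.$$
In particular, $A\nabla H$ is locally Lipschitz across the axis $y=\pi/2$. Since $(\frac\pi2-y)\tan y\le1$,
$$\mathcal LH=\frac{bq^2}mh'+O(h')\ge\frac{q^2}4h'.\tag{3.3}$$

*A boundary layer.* In the region $q\cos y\ge16$, let
$$Z=h\,e^{-(\mu-1)y}(\cos y)^{-b-1}.$$
Then $Z_y=-\lambda Z$, where $\lambda=\mu-1-(b+1)\tan y$. In this region,
$$\lambda-(b+1)\sec y\ge\frac{bq}4-1\ge1.$$
In particular, $0<Z\le h$. Using $1+\tan y\ge\sec y$, we find
$$bqZ_y+m(Z_{yy}-b\tan y\,Z_y)=m\big[(b+1)\sec^2y-\lambda(1+\tan y)\big]Z\le-Z.$$
The remaining terms of $\mathcal LZ$ are $O(q^{-1})Z$. This follows from (3.1), from $\tan y\le q$, and from
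$$Z_t,\,Z_{tt}=O(q^{-3})Z,\qquad Z_{ty}=O(q^{-2})Z,\qquad Z_y=O(q)Z.$$
Thus $\mathcal LZ\le0$.

*Cutting off.* Fix a smooth $\zeta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,16]$ and equals $1$ on $[32,\infty)$. Let $\chi=\zeta(q\cos y)$. Where $16\le q\cos y\le32$, we have $\frac\pi2-y\le C/q$, and so $Z\le Cq^{b+1}e^{-\pi\mu/2}h$. We also have
$$\chi_t,\,\chi_{tt}=O(q^{-3}),\quad\chi_{ty}=O(q^{-2}),\quad\chi_y=O(q),\quad\chi_{yy}=O(q^2),\quad Z_{yy}=O(q^2)Z.$$
Hence, in this transition region,
$$|\mathcal L(\chi Z)|\le Cq^2Z\le Cqh'.$$
By (3.3), the function $w=H-2\chi Z$ is a subsolution when $q_0$ is large. It equals $H-2h\le0$ on the equator, and it equals $H\ge h/2$ near the axis. ∎

The next lemma is the usual removability of a point.

**Lemma 5.** *Suppose $A\xi\cdot\xi\ge\Gamma^{-1}|\xi|^2$ and $|A|\le\Gamma$ in $B_1$, where $\Gamma$ is a constant multiple of $\log(e/|x|)$. Consider bounded functions that are $H^1$ outside every neighbourhood of $0$.*

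*In this class, the comparison principle holds in $B_1\setminus\{0\}$ and in $B_1^+$, with no condition at $0$. For Lipschitz data on $\partial B_1$ there is a unique solution in $B_1\setminus\{0\}$. It is a finite-energy solution in $B_1$ and a limit of smooth functions in the energy norm.*

*Proof.* Take cutoffs $\eta_\epsilon$ equal to $0$ in $B_\epsilon$ and to $1$ outside $B_{2\epsilon}$. Since $d\ge3$, we can arrange that $\int\Gamma^3|\nabla\eta_\epsilon|^2\to0$.

Let $z$ be a bounded subsolution that is nonpositive on the boundary. Testing with $\eta_\epsilon^2z_+$ gives
$$\int\eta_\epsilon^2A\nabla z_+\cdot\nabla z_+\le4\|z\|_\infty^2\int\Gamma^3|\nabla\eta_\epsilon|^2\to0.$$
This proves comparison and uniqueness. For existence, replace $A$ by $I$ in $B_\epsilon$ and pass to the limit, using the maximum principle and Caccioppoli's inequality.

Let $\varphi$ be a Lipschitz extension of the data. Testing with $\eta_\epsilon^2(u-\varphi)$ shows that the solution $u$ has finite energy. Multiplying test functions by $\eta_\epsilon$ then extends the equation across $0$. Finally, $\eta_\epsilon u\to u$ in the energy norm, and $\eta_\epsilon u$ can be smoothed because $A$ is uniformly elliptic near its support. ∎

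Suppose that $A=\rho M$ satisfies the hypothesis of Lemma 5. Take as boundary data the odd extension of $w_+|_{\partial B_1}$. The solution $u$ is odd in $x_d$ by uniqueness, and $u\ge w$ in $B_1^+$ by comparison. It is continuous away from $0$, and
$$u(e^te_d)=-u(-e^te_d)\ge\tfrac12h(t).\tag{3.4}$$

### Proof of Theorem 1(b) for $\nu=2$ and $\nu=4$

Take $\rho=1$ and $q$ constant. For $\nu=2$, use (S) with $q^2+2=K$. For $\nu=4$, use (N) with $q^2+1=K$. In both cases $\pi\mu/2=c_\nu\sqrt K+O(1)$, so
$$\beta\le CK^{d/2}e^{-c_\nu\sqrt K}.\tag{3.5}$$
Since $h(t)=e^{\beta t}$, inequality (3.4) excludes every Hölder exponent larger than $\beta$. ∎

## 4. Scalar conductivities

We realize (S) as a laminate. Let $a_0(t)>0$ and $K(t)$ be smooth, with $K$ large. Define $q$ and $\rho$ by
$$q^2+2=\frac{(K+1)^2}{4K},\qquad\rho=\frac{2a_0K}{K+1}.\tag{4.1}$$
Then $q=\frac12\sqrt K+O(1)$, so $\pi\mu/2=c_1\sqrt K+O(1)$. Thus (3.5) holds with $\nu=1$.

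Let $A=\rho M$ be of type (S), and put
$$\phi=\int_0^t\frac{d\tau}{q(\tau)}-|y|,\qquad
a^\epsilon=\begin{cases}a_0&\text{if }\lfloor\phi/\epsilon\rfloor\text{ is even},\\ a_0K&\text{otherwise}.\end{cases}$$

**Lemma 6.** *Let $O\subset B_1$ be an annulus centred at $0$, with positive inner radius. If $u^\epsilon\rightharpoonup u$ in $H^1(O)$ and $\operatorname{div}(a^\epsilon\nabla u^\epsilon)=0$, then $a^\epsilon\nabla u^\epsilon\rightharpoonup A\nabla u$ in $L^2(O)$.*

*Proof.* This is the lamination formula of Murat and Tartar [MT]. We recall the argument. Let $\Sigma$ be a weak limit point of the fluxes. It suffices to identify $\Sigma$ locally, away from the equator and the axis.

There $\phi$ is smooth. Put $n=\nabla\phi/|\nabla\phi|$. By (4.1), $A$ acts on $n$ as the harmonic mean $\rho$ of $a_0$ and $a_0K$, and on $n^\perp$ as their arithmetic mean. For $\xi\in\mathbb R^d$, let
$$\Xi^\epsilon=\xi+(\rho/a^\epsilon-1)(\xi\cdot n)n.$$
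Then $\Xi^\epsilon\rightharpoonup\xi$ and $a^\epsilon\Xi^\epsilon\rightharpoonup A\xi$. The oscillations occur only in the direction $n$, so $\operatorname{curl}\Xi^\epsilon$ and $\operatorname{div}(a^\epsilon\Xi^\epsilon)$ are locally bounded, uniformly in $\epsilon$. Applying the div–curl lemma in both ways to $a^\epsilon\nabla u^\epsilon\cdot\Xi^\epsilon$ gives $\Sigma\cdot\xi=\nabla u\cdot A\xi$. ∎

### Proof of Theorem 1(b) for $\nu=1$

Take $a_0=1$, $K$ constant, and $\epsilon=1/(2jq)$ with $j\in\mathbb N$. The resulting conductivity $a_j$ equals $1$ or $K$ according to the parity of
$$\big\lfloor2j\,(\log|x|-q|y|)\big\rfloor.$$
It is even in $x_d$ and invariant under $x\mapsto x/e$.

For continuous data $\varphi$ on $S$, let $u_j$ solve the Dirichlet problem for $a_j$ in $B_1$, and set $\mathcal T_j\varphi(\omega)=u_j(\omega/e)$. Define $\mathcal T$ in the same way for $A$. By the maximum principle and the interior Hölder estimate, these operators are uniformly bounded from $C^0(S)$ to $C^{0,2s}(S)$, for some $s\in(0,\frac12)$ depending on $d$ and $K$. They are therefore compact on the space $\mathcal X$ of complex $C^{0,s}$ functions that are odd in $x_d$.

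By Lemma 6, $\mathcal T_j\varphi\to\mathcal T\varphi$ in $C^0$ for Lipschitz $\varphi$. By density, the same holds for continuous $\varphi$. The convergence is uniform on the unit ball of $\mathcal X$, which is precompact in $C^0$. Interpolation between $C^0$ and $C^{0,2s}$ now gives $\mathcal T_j\to\mathcal T$ in the operator norm of $\mathcal X$.

For the data used in (3.4), we have $\mathcal T^i\varphi(e_d)\ge\frac12e^{-i\beta}$ for every $i\ge1$. So the compact operator $\mathcal T$ has an eigenvalue of modulus at least $e^{-\beta}$. Isolated eigenvalues of finite multiplicity persist under small norm perturbations [Ka, IV.3.5]. Hence, for large $j$, the operator $\mathcal T_j$ has an eigenvalue $\lambda$ with $|\lambda|>e^{-2\beta}$.

The corresponding solution is a nonzero odd Bloch wave:
$$u(x/e)=\lambda u(x).$$
Its real or imaginary part is not Hölder continuous at $0$ with exponent $2\beta$. By (3.5), this completes the proof of Theorem 1. ∎

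## 5. Proof of Theorem 2

In this section, constants may also depend on $\gamma$, $\tau$, the field and the solution.

### Part (b)

Let $\gamma<c_\nu$. For large $t_*$, set
$$K(t)=\gamma^{-2}\log^2(t_*-t),\qquad\Lambda(x)=K(\log|x|).$$
Then $\exp\exp(\gamma\sqrt\Lambda)=e^{t_*}/|x|$ is integrable.

We use the field $A=\rho M$ of type (S). For $\nu=2$, take $q^2+2=K$ and $\rho=K^{-\theta}$. For $\nu=1$, use (4.1) with $a_0=K^{-\theta}$. In both cases, (1.2) and the hypothesis of Lemma 5 hold.

The function $q$ is comparable to $\log(t_*-t)$, while $q'$, $q''$ and $\rho'/\rho$ are $O((t_*-t)^{-1})$. So (3.1) holds for large $t_*$. By (3.2),
$$\beta(t)\le C\log^d(t_*-t)\,(t_*-t)^{-c_\nu/\gamma},$$
which is integrable on $(-\infty,0)$. Hence $h\ge h_\infty>0$, and (3.4) gives a discontinuous solution. This settles the case $\nu=2$.

For $\nu=1$, we make the field scalar one annulus at a time. Let $A^{(0)}=A$. Obtain $A^{(i+1)}$ from $A^{(i)}$ by replacing it with $a^{\epsilon_i}I$ on $\{e^{-i-1}<|x|<e^{-i}\}$. Each of these fields satisfies (1.2). Let $u^{(i)}$ be the solution given by Lemma 5, always with the boundary data used in (3.4).

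We claim that, for fixed $i$, $u^{(i+1)}\to u^{(i)}$ uniformly as $\epsilon_i\to0$. Away from $0$, the functions $u^{(i+1)}$ are bounded in $H^1$. They are also equicontinuous there, by the De Giorgi–Nash estimate up to the boundary. By Lemma 6 and uniqueness, their only limit point is $u^{(i)}$. In $B_{e^{-i-2}}$ both functions solve the same equation, so comparison extends the uniform convergence to that ball.

Choose $\epsilon_i$ successively so that
$$\|u^{(i+1)}-u^{(i)}\|_\infty\le2^{-i-3}h_\infty.$$
The limiting field is scalar and satisfies (1.2). The uniform limit $u^{(\infty)}$ is a bounded solution for this field in the punctured ball, so Lemma 5 applies to it. It is continuous away from $0$, and
$$u^{(\infty)}(re_d)\ge h_\infty/4,\qquad u^{(\infty)}(-re_d)\le-h_\infty/4\qquad(0<r<1).$$
It therefore has no continuous representative. ∎

### Part (a)

After restricting to a smaller ball and rescaling, we may assume that $u\in W^{1,1}(B_1)$ and that $\mathcal E=A\nabla u\cdot\nabla u\in L^1(B_1)$. Both $|\nabla u|$ and $|A\nabla u|$ are at most $(\Lambda\mathcal E)^{1/2}$, so they lie in $L^p(B_1)$ for every $p<2$.

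For large $K$, let $A_K=A$ on $\{\Lambda\le K\}$ and $A_K=I$ elsewhere. Then $K^\theta A_K\in\mathcal A_\nu(K)$, and
$$\operatorname{div}(A_K\nabla u)=\operatorname{div}\mathbf f,\qquad
\mathbf f=(A_K-A)\nabla u,\qquad|\mathbf f|\le2(\Lambda\mathcal E)^{1/2}\mathbf 1_{\{\Lambda>K\}}.$$

We use Meyers' perturbation argument [Me], keeping track of $K$. The orthogonal projection $\Pi$ of $L^2(B_1;\mathbb R^d)$ onto $\nabla H_0^1(B_1)$ has norm $1$. It is bounded on $L^{3/2}$ by Calderón–Zygmund theory. By interpolation, there is $C_2=C_2(d)$ such that
$$\|\Pi\|_{L^p\to L^p}\le1+\frac1{2K}\qquad\text{for}\quad\frac1p=\frac12+\frac1{C_2K}.$$
We have $\|I-K^{\theta-1}A_K\|_\infty\le1-1/K$. A Neumann series therefore shows that $\operatorname{div}(A_K\nabla\,\cdot)$ is an isomorphism from $W_0^{1,p}$ to $W^{-1,p}$. It also shows that the solution $z\in W_0^{1,p}$ of $\operatorname{div}(A_K\nabla z)=\operatorname{div}\mathbf f$ satisfies $\|\nabla z\|_p\le4K\|\mathbf f\|_p$.

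For large $K$ and $\Lambda>K$, we have $\Lambda^{C_2K/2}\le\exp(\frac12e^{\gamma\sqrt\Lambda})$. Hölder's inequality and (1.2) give
$$\|z\|_{L^1}\le CK\Big(\int_{\{\Lambda>K\}}\Lambda^{C_2K/2}\Big)^{1/(C_2K)}
\le CK\exp\Big(-\frac{e^{\gamma\sqrt K}}{2C_2K}\Big).\tag{5.1}$$

The function $\tilde u=u-z\in W^{1,p}$ solves $\operatorname{div}(A_K\nabla\tilde u)=0$. For a cutoff $\eta\in C_c^\infty(B_1)$,
$$\operatorname{div}(A_K\nabla(\eta\tilde u))=\operatorname{div}(\tilde uA_K\nabla\eta)+A_K\nabla\tilde u\cdot\nabla\eta\in H^{-1},$$
because $p\ge2d/(d+2)$ for large $K$. Uniqueness in $W_0^{1,p}$ implies that $\tilde u\in H^1_{\rm loc}$.

Moser's local boundedness estimate [Mo], whose constant is polynomial in the ellipticity ratio, gives $\sup_{B_{3/4}}|\tilde u|\le CK^C\|\tilde u\|_{L^1}\le CK^C$. Apply Theorem 1(a) to $\tilde u$. For $x\in B_{1/2}$ and $r<1/4$, we obtain
$$\frac1{|B_r|}\int_{B_r(x)}|u-(u)_{B_r(x)}|\le Cr^{-d}\|z\|_{L^1}+CK^Cr^{\alpha},
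\qquad\alpha=K^{-C}e^{-c_\nu\sqrt K}.\tag{5.2}$$

Given $0<\tau<1-c_\nu/\gamma$, choose $\gamma'\in(c_\nu,\gamma)$ and $\tau'$ with $\tau<\tau'<1-c_\nu/\gamma'$. For small $r$, put $L=\log(1/r)$ and define $K$ by $e^{\gamma'\sqrt K}=L$. Since $\gamma>\gamma'$, estimate (5.1) gives $\|z\|_{L^1}\le r^{d+1}$. Also,
$$\alpha L=K^{-C}L^{1-c_\nu/\gamma'}\ge2L^{\tau'}.$$
So the mean oscillation in (5.2) is at most $\exp(-L^{\tau'})$ for all small $r$, uniformly in $x\in B_{1/2}$.

Summing over dyadic radii shows that the averages of $u$ converge uniformly on $B_{1/2}$. Their limit is a continuous representative of $u$, with modulus $O\big(\exp(-(\log\frac1r)^\tau)\big)$. ∎
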